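\documentclass[12pt]{amsart}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\dd}{\boldsymbol{d}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\eu}{eu}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Quiver coefficients of Dynkin type]{Quiver coefficients of Dynkin type are Schubert structure constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every coefficient in Buch's expansion of a quiver polynomial of type $A$, $D$ or $E$, in any orientation, is a single structure constant of the cohomology ring of a flag manifold of type $A$. The three permutations are constructed explicitly. The theorem holds for the iterated residue generating functions of all star-shaped quivers, and in this generality every Schubert structure constant occurs.
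\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a Dynkin quiver with a vector space $E_i$ at each vertex. The group $G=\prod GL(E_i)$ has finitely many orbits on the space $V$ of representations, and the equivariant class of an orbit closure $\overline\Omega$ is its quiver polynomial. Let $M_i$ be the direct sum of the spaces at the tails of the arrows ending at $i$. Buch \cite{buch} expanded the quiver polynomial in products of Schur classes,
\[
[\overline\Omega]=\sum_\mu c_\mu(\overline\Omega)\prod_i s_{\mu_i}(E_i-M_i),
\]
and conjectured that the \emph{quiver coefficients} $c_\mu(\overline\Omega)$ are nonnegative. The purpose of this paper is to identify these numbers.

\smallskip

{\em History.} For equioriented quivers of type $A$ the coefficients were introduced by Buch and Fulton \cite{BF}, and positive formulas were proved by Knutson, Miller and Shimozono \cite{KMS}. Buch, Sottile and Yong \cite{BSY} then showed that each of them is one of the structure constants in
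\[
\Sch_u\Sch_v=\sum_w c_{u,v}^w\,\Sch_w ,
\]
where $\Sch_u$ is a Schubert polynomial. Their proof starts from the Zelevinsky map, which identifies the orbit closure with an open part of a Schubert variety. Kinser and Rajchgot \cite{KR} extended this map to all orientations of type $A$. For general Dynkin quivers the formulas of Buch \cite{buch} and the iterated residue formula of Rim\'anyi \cite{R} compute the coefficients, but with cancellation.

A related problem is to count flags of subrepresentations of a general representation. Derksen, Schofield and Weyman \cite{DSW} expressed the number of single subrepresentations by Littlewood--Richardson coefficients, and Fei \cite{Fei} gave signed formulas for longer flags. On the Schubert side, Lam \cite{Lam} has recently given a counting rule for all the numbers $c_{u,v}^w$; see also \cite{nonneg}. An identification of a number with some $c_{u,v}^w$ therefore now comes with a counting rule.

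\smallskip

{\em Quiver coefficients and Schubert calculus.} We prove the following.
\begin{itemize}
\item For every Dynkin quiver, every orbit $\Omega$ and every $\mu$ there are explicit permutations $u,v,w$ of polynomial size with $c_\mu(\overline\Omega)=c_{u,v}^w$. The same holds for the coefficients of Rim\'anyi's generating function attached to any sequence of vertices and ranks, for any star-shaped quiver (Theorem \ref{thm:main}).
\item Every Schubert structure constant is such a coefficient, for a star-shaped quiver with three legs (Theorem \ref{thm:converse}).
\end{itemize}
Thus for star-shaped quivers the positivity problem raised in \cite{R} is equivalent to the positivity problem of Schubert calculus. In particular the quiver polynomials of types $D$ and $E$ are governed by flag manifolds of type $A$.

We do not compare orbit closures with Schubert varieties. Instead we write $c_\mu$ as an integral over a product of flag manifolds, one for each vertex, with a Schur class inserted at every vertex. The main step (Section \ref{sec:transport}) moves these insertions along the legs to the branch vertex, where they combine into Schubert classes.

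All results are in cohomology. We do not obtain the $K$-theoretic analogue, which \cite{BSY} proves in the equioriented case.

\section{Combinatorics of flags}

We work over $\C$, with integral cohomology. The top Chern class of a bundle $A$ is $\eu(A)$. An integral over one factor of a product means the push-forward to the other factors.

\subsection{Schur classes}

If $A$ and $B$ have Chern roots $\alpha$ and $\beta$, put
\[
\sum_n h_n(A-B)\,\xi^n=\frac{\prod(1-\beta\xi)}{\prod(1-\alpha\xi)},\qquad
s_\lambda(A-B)=\det\big(h_{\lambda_i+j-i}(A-B)\big).
\]
Then $s_\lambda(-B)=s_{\lambda'}(B^*)$, where $\lambda'$ is the conjugate partition. For $\lambda\subset(k^e)$ let $\lambda^\vee=(k-\lambda_e,\dots,k-\lambda_1)$. For bundles $K$ and $E$ of ranks $k$ and $e$ we have the Cauchy identity
\begin{equation}\label{eqn:cauchy}
\eu(K^*\otimes E)=\sum_{\lambda\subset(k^e)} s_\lambda(-K)\,s_{\lambda^\vee}(E).
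\end{equation}
Suppose that $K$ and $E$ are the tautological sub and quotient bundles of a Grassmann bundle with projection $\pi$. Taking them from the two factors of the fiber square, the left side of (\ref{eqn:cauchy}) is the class of the relative diagonal. The classes $s_\lambda(-K)$ form a basis over the cohomology of the base, so
\begin{equation}\label{eqn:dual}
\pi_*\big(s_\lambda(-K)\,s_{\mu^\vee}(E)\big)=\delta_{\lambda\mu}\qquad\text{for }\lambda,\mu\subset(k^e).
\end{equation}

\subsection{Types, and the $T$-operations}

A \emph{type} is a finite sequence $a=(a_t)$ of nonnegative integers, with sum $|a|$. Let $\Fl(a)$ be the manifold of increasing filtrations $(F_t)$ of $\C^{|a|}$ with $\dim F_t/F_{t-1}=a_t$. Its tautological subquotients, called its \emph{pieces}, are denoted by the corresponding capital letter: $A_t=F_t/F_{t-1}$. Inserting zeros into a type does not change the flag manifold.

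For two sequences of bundles of the same length define
\[
\Gamma(A,B)=\prod_{s<t}\eu(A_s^*\otimes B_t).
\]
On $\Fl(a)\times\Fl(b)$ this is the Euler class of the bundle of all linear maps $\C^{|a|}\to\C^{|b|}$ modulo those that respect the filtrations. For $a=b$ it is the class of the diagonal.

\begin{definition}
For types $a,b$ of the same length define two maps from $H^*(\Fl(a))$ to $H^*(\Fl(b))$ by
\[
T_{a\to b}f=\int_{\Fl(a)}\Gamma(A,B)\,f,\qquad
T_{a\leftarrow b}f=\int_{\Fl(a)}\Gamma(B,A)\,f .
\]
\end{definition}

Both $T_{a\to a}$ and $T_{a\leftarrow a}$ are the identity.

\subsection{Simple classes}

Call a class on a flag manifold \emph{simple} if it is a Schubert class or zero. We use the following standard facts; see \cite{Mac} and \cite[Ch.~2, 3]{Man}.

Let $x_1,\dots,x_{|a|}$ be the Chern roots of the $A_t^*$, listed with $t$ increasing. If $\Sch_u$ involves only these variables and is symmetric in the roots of each piece, then $\Sch_u(x)$ is a Schubert class of $\Fl(a)$ for $u\in S_{|a|}$, and is zero otherwise. Dually, the same holds for the Chern roots of the $A_t$, listed with $t$ decreasing. For a Young diagram $\lambda$, let $w_\lambda$ be the dominant permutation with code $\lambda$. Then $\Sch_{w_\lambda}=x^\lambda$, and
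\begin{equation}\label{eqn:dominant}
\prod_{(i,j)\in\lambda}(x_i+y_j)=\sum\Sch_u(x)\,\Sch_v(y),
\end{equation}
the sum being over $w_\lambda=v^{-1}u$ with $\ell(u)+\ell(v)=|\lambda|$.

\begin{lemma}\label{lem:T}
The $T$-operations send simple classes to simple classes.
\end{lemma}

\begin{proof}
Let $x$ be the roots of the $A_s^*$ with $s$ increasing, and $y$ the roots of the $B_t$ with $t$ decreasing. Then $\Gamma(A,B)$ has the form (\ref{eqn:dominant}). In that sum $u$ and $v$ determine each other. By linear independence of Schubert polynomials, every factor involves only the given variables and has the symmetries of the left side. Hence $\Gamma(A,B)=\sum\sigma\otimes\sigma'$, where each Schubert class of either manifold occurs at most once. Poincar\'e duality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:concat}
Suppose that the first $r$ pieces of a flag manifold are $K_r,\dots,K_1$, in this order, all of rank $k$. Let $\lambda^1,\dots,\lambda^r$ be partitions with at most $k$ parts and $\lambda^{i+1}_k\ge\lambda^i_1+k$. Then $\prod_i s_{\lambda^i}(K_i^*)$ is simple.
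\end{lemma}

\begin{proof}
Consider the monomial whose exponents on the roots of $K_i^*$ are $\lambda^i_j+k-j$. The exponents decrease, so it is a Schubert polynomial. The longest divided difference operators of the $r$ blocks turn it into the given product, and divided differences send Schubert polynomials to Schubert polynomials or zero.
\end{proof}

The next lemma is a form of the pattern map of Bergeron and Sottile \cite{BS}.

\begin{lemma}\label{lem:sum}
Let $b^1,\dots,b^m$ be types of the same length, let $b$ be their sum, and let $\iota:\prod_l\Fl(b^l)\to\Fl(b)$ be the direct sum embedding. Given simple classes $\theta^l,\tau^l$ on $\Fl(b^l)$, there are simple classes $\hat\theta,\hat\tau$ on $\Fl(b)$ with
\[
\iota_*\Big(\prod_l\theta^l\tau^l\Big)=\hat\theta\,\hat\tau .
\]
\end{lemma}

\begin{proof}
We may assume that all the classes are nonzero. Write $\C^{|b|}=W_1\oplus\dots\oplus W_m$, and let $Z$ be the image of $\iota$. Let $B^\pm$ be the groups of upper and lower triangular matrices, and $P^\pm$ the block triangular groups. There are coordinate flags $x^\pm\in Z$ such that $\prod\theta^l$ and $\prod\tau^l$ are the classes of the closures $X^\pm\subset Z$ of their orbits under the block diagonal parts of $B^\pm$. Define $\hat\theta$ and $\hat\tau$ as the classes of $\hat X^\pm=\overline{B^\pm x^\pm}$.

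A flag $F\in\hat X^+\cap\hat X^-$ satisfies, for all $t$ and $l$,
\[
\dim F_t\cap W_{\le l}\ge\dim x^+_t\cap W_{\le l},\qquad
\dim F_t\cap W_{>l}\ge\dim x^-_t\cap W_{>l}.
\]
The right sides add up to $\dim F_t$. Hence each $F_t$ is the direct sum of its intersections with the $W_l$, and $F\in Z$. The orbit $P^\pm Z$ retracts onto $Z$ by taking associated graded flags, and the retraction maps $B^\pm x^\pm$ into $X^\pm$. So $\hat X^\pm\cap Z=X^\pm$, and $\hat X^+\cap\hat X^-=X^+\cap X^-$. Opposite Schubert varieties meet generically transversally, both in $Z$ and in $\Fl(b)$, which gives the formula.
\end{proof}

In all three lemmas the permutations indexing the resulting classes can be computed in polynomial time.

\section{Quiver representations, quiver coefficients}

\subsection{Flags of subrepresentations}

Let $Q=(Q_0,Q_1)$ be a quiver without oriented cycles, and let $e\in\N^{Q_0}$ be nonzero. Put $E_i=\C^{e_i}$ and $V=\bigoplus_{i\to j}\Hom(E_i,E_j)$. Here and below, sums and products over $i\to j$ run over arrows.

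Fix a sequence $\dd=(d^1,\dots,d^p)$ of dimension vectors with sum $e$. Let $\tilde V$ be the variety of representations in $V$ together with a flag of subrepresentations $0=X_0\subset\dots\subset X_p$, where $X_t/X_{t-1}$ has dimension vector $d^t$. It is a vector bundle over a product of flag manifolds, and the projection $\rho:\tilde V\to V$ is proper. Define
\[
P_{\dd}=\rho_*(1)\in H^*_G(V).
\]
Regard the $E_i$ as bundles over $BG$. Let $\pi$ be the fiber product of their flag bundles, with pieces $E_{i,t}$ of rank $d^t_i$. Since $\tilde V$ is a subbundle of $\pi^*V$, we have
\begin{equation}\label{eqn:P}
P_{\dd}=\pi_*\prod_{i\to j}\Gamma(E_{i,\bullet},E_{j,\bullet}).
\end{equation}

A sequence of vertices $(i_1,\dots,i_p)$ with ranks $(r_1,\dots,r_p)$ gives the sequence $\dd$ in which $d^{p+1-t}$ is $r_t$ at the vertex $i_t$ and zero elsewhere. In that case $P_{\dd}$ is the push-forward evaluated by the iterated residue formula of \cite{R}. Every $\dd$ can be refined to this form without changing $\tilde V$, by splitting off tails before heads. Reineke \cite[Thm.~2.2]{reineke} proved that for every orbit $\Omega$ of a Dynkin quiver there is an explicit such sequence for which $\rho$ is a resolution of $\overline\Omega$. For that sequence $P_{\dd}=[\overline\Omega]$.

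\subsection{Quiver coefficients}

Let $M_j=\bigoplus_{i\to j}E_i$, of rank $m_j$. The products $\prod_i s_{\mu_i}(E_i-M_i)$, where $\mu_i$ has at most $e_i$ parts, form a basis of $H^*_G(V)$ \cite[Sect.~3]{buch}. Define integers $c_\mu(\dd)$ by
\begin{equation}\label{eqn:expansion}
P_{\dd}=\sum_\mu c_\mu(\dd)\prod_i s_{\mu_i}(E_i-M_i).
\end{equation}

\section{The main result}

\subsection{Statement}

A quiver is \emph{star-shaped} if its underlying graph is a union of paths, the \emph{legs}, which have one common endpoint $0$ and are otherwise disjoint. The orientation is arbitrary. All connected Dynkin quivers are star-shaped.

\begin{theorem}\label{thm:main}
Let $Q$ be star-shaped. For every $\dd$ and $\mu$ there are permutations $u,v,w\in S_n$, with $n\le 7\,|Q_0|^2\big(\sum_i e_i\big)^2$, such that
\[
c_\mu(\dd)=c_{u,v}^w .
\]
They can be computed from $Q$, $\dd$ and $\mu$, written in unary, in polynomial time. In particular every quiver coefficient of a Dynkin quiver is a Schubert structure constant.
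\end{theorem}

\begin{theorem}\label{thm:converse}
Let $u,v,w\in S_n$ with $\ell(u)+\ell(v)=\ell(w)$. For the quiver with three inward legs of length $n-1$ there is an explicit $\dd$ with $c_{u,v}^w=c_\emptyset(\dd)$.
\end{theorem}

The proofs are in Section \ref{sec:proof}. If $Q$ has a single vertex then $P_{\dd}$ is $0$ or $1$, so we assume that there is at least one leg.

\subsection{The three permutations}\label{sec:recipe}

Choose an integer $k\ge1$ with $k\ge\deg P_{\dd}$ and $k\ge m_i$ for all $i$. Define integers $w_j$, $n_j$ and types $a^j$ by
\begin{equation}\label{eqn:types}
w_j=k+e_j-m_j,\qquad n_j=w_j+\sum_{i\to j}n_i,\qquad a^j=(n_j-e_j,\,d^1_j,\dots,d^p_j).
\end{equation}
By induction $n_j\ge k+e_j$, and $n_j\ge n_i$ for every arrow $i\to j$. Put $N=k+2\max_i n_i$. Only those $\mu$ with $\mu_i\subset(k^{e_i})$ for all $i$ occur in (\ref{eqn:expansion}), and we fix one of them.

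For a type $b=(b_0,\dots,b_p)$ write
\[
b^\circ=(b_0,0,b_1,\dots,b_p,0),\qquad
b[m]=(\underbrace{k,\dots,k}_{m},\,b,\,\underbrace{N-k,\dots,N-k}_{m}).
\]

{\em Two classes for each leg.} Consider a leg with consecutive vertices $0,1,\dots,r$. Define classes $\theta_i$ on $\Fl(a^i[r-i])$ by $\theta_r=1$ and, with $m=r-i$,
\begin{equation}\label{eqn:theta}
\theta_{i-1}=
\begin{cases}
T_{(a^i)^\circ[m]\,\leftarrow\, a^{i-1}[m+1]}\ \theta_i &\text{if } i-1\to i,\\[3pt]
T_{a^i[m+1]\,\to\, a^{i-1}[m+1]}\ T_{(a^i)^\circ[m]\,\leftarrow\, a^{i}[m+1]}\ \theta_i &\text{if } i\to i-1.
\end{cases}
\end{equation}
Put $\theta=\theta_0$. Denote the pieces of $\Fl(a^0[r])$ by
\[
K_r,\dots,K_1,\ A'_0,\dots,A'_p,\ L_1,\dots,L_r .
\]
For $1\le i\le r$ let $g_i=\min(n_{i-1},n_i)$, and define an integer $q_i$ and a partition $\lambda^i$ by
\begin{equation}\label{eqn:exponents}
\begin{aligned}
q_i&=g_i+\sum_{j=1}^{i}(n_{j-1}-g_j),\\
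\lambda^i_s&=N-k-(\mu_i')_{k+1-s}+g_i+\sum_{j=1}^{i-1}(N+g_j-n_j)\qquad(1\le s\le k).
\end{aligned}
\end{equation}
Then $q_1=n_0$ and $q_{i+1}-q_i=n_i-g_i\ge0$. Also
\[
\lambda^{i+1}_k-\lambda^i_1\ \ge\ N-n_i+g_{i+1}-e_{i+1}\ \ge\ k .
\]
By Lemmas \ref{lem:T} and \ref{lem:concat}, the classes $\theta$ and $\tau=\prod_i s_{\lambda^i}(K_i^*)$ on $\Fl(a^0[r])$ are simple.

\smallskip

{\em Joining the legs.} Write $b^l$, $\theta^l$, $\tau^l$ for the type $a^0[r]$ and the two classes of the $l$th leg. Let $q$ be the largest of the numbers $q_i$ over all legs. Let $c$ be the type $a^0$ followed by $q-n_0$ ones. Insert zeros into $c$ and the $b^l$ to give them a common length, in such a way that
\begin{itemize}
\item the entries of $a^0$ have the same positions in all these types;
\item the entries of $c$ strictly before the position of any piece $L_i$ add up to $q_i$.
\end{itemize}
This is possible because $n_0=q_1\le q_2\le\cdots$ on each leg. Let $b=\sum_l b^l$, and let $\hat\theta,\hat\tau$ be the classes on $\Fl(b)$ given by Lemma \ref{lem:sum}.

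Embed $\Fl(a^0)$ in $\Fl(c)$ by continuing a flag in $\C^{n_0}$ with the coordinate subspaces $\C^{n_0+1}\subset\dots\subset\C^q$. On $\Fl(a^0)$ let $E_0$ be the quotient of $\C^{n_0}$ by the first piece. Let $Y\subset\Fl(a^0)$ be the Schubert variety of class $s_{\mu_0^\vee}(E_0)$. It is also a Schubert variety of $\Fl(c)$, so $\omega=T_{c\to b}[Y]$ is simple. We will prove
\begin{equation}\label{eqn:main}
c_\mu(\dd)=\int_{\Fl(b)}\hat\theta\;\hat\tau\;\omega .
\end{equation}

This implies Theorem \ref{thm:main}. If the three classes are nonzero, let $u$, $v$, $w$ be the permutations indexing $\hat\theta$, $\hat\tau$ and the Schubert class Poincar\'e dual to $\omega$. Otherwise $c_\mu(\dd)=0$, and we take any vanishing structure constant. For the size, we may choose $k=(\sum e_i)^2$. Then $n_i\le2k|Q_0|$ and $N\le5k|Q_0|$, so $|b|\le|Q_0|(n_0+N)\le7k|Q_0|^2$.

\section{A concrete calculation}

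We follow the construction in the smallest case. Let $Q$ be $1\to0$ with $e_0=e_1=1$, and let $\Omega=\{0\}$, so that $[\overline\Omega]=s_1(E_0-E_1)$. Here $d^1$ is supported at the vertex $1$ and $d^2$ at the vertex $0$. With $k=1$ we get
\[
n_1=2,\quad n_0=3,\qquad a^1=(1,1,0),\quad a^0=(2,0,1).
\]
For this one-vertex leg the proof works with the smaller value $N=2$, which we use.

The first operation in (\ref{eqn:theta}) gives $x_1+x_2$ on the complete flag manifold of $\C^4$. The second gives $\theta=x_1x_2x_3$ on the manifold of flags $F^1\subset F^3\subset F^4\subset\C^5$, where superscripts are dimensions. This is the condition that $F^3$ lie in a fixed hyperplane $H$.

For $\mu_0=(1)$ and $\mu_1=\emptyset$ we have $\tau=x_1^3$, the condition that $F^1$ lie in a fixed plane $\Pi$. The class $\omega$ is the condition that $F^4$ contain a fixed $3$-space $D$. For general $H,\Pi,D$ there is exactly one solution,
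\[
F^1=\Pi\cap H,\qquad F^4=D+F^1,\qquad F^3=F^4\cap H .
\]
For $\mu_0=\emptyset$ and $\mu_1=(1)$, the class $\omega$ also requires $F^3$ to contain a fixed vector of $D$. This is incompatible with $F^3\subset H$. So (\ref{eqn:main}) gives the coefficients $1$ and $0$, as it should.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:converse}}\label{sec:proof}

\subsection{Quiver coefficients as integrals}

Let $A^i=(A^i_0,\dots,A^i_p)$ be the pieces of $\Fl(a^i)$. From now on $E_i$ also denotes the bundle $\C^{n_i}/A^i_0$, of rank $e_i$.

\begin{proposition}\label{prop:integral}
For every quiver without oriented cycles, with the types (\ref{eqn:types}),
\[
c_\mu(\dd)=\int_{\prod_i\Fl(a^i)}\ \prod_{i\to j}\Gamma(A^i,A^j)\ \prod_i s_{\mu_i^\vee}(E_i).
\]
\end{proposition}

\begin{proof}
Let $U$ be the projective representation with $U_j=\C^{w_j}\oplus\bigoplus_{i\to j}U_i$, the arrows being the inclusions. Thus $\dim U_j=n_j$. Let $\mathcal X$ be the variety of subrepresentations $S\subset U$ whose quotient $E$ has dimension vector $e$. It is the framed quiver moduli space of \cite{framed}.

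Order the vertices so that tails precede heads. Once the earlier $S_i$ are chosen, $S_j$ is any subspace of the right dimension containing $\bigoplus_{i\to j}S_i$. Equivalently, $E_j$ is any rank $e_j$ quotient of $\C^{w_j}\oplus M_j$. So $\mathcal X$ is a tower of Grassmann bundles, and its class in the product of the Grassmannians of the $U_i$ is $\prod_{i\to j}\eu(S_i^*\otimes E_j)$.

The kernel $R_j$ of $\C^{w_j}\oplus M_j\to E_j$ has rank $k$, and $s_\lambda(E_j-M_j)=s_\lambda(-R_j)$. Evaluate (\ref{eqn:expansion}) on $\mathcal X$ and apply (\ref{eqn:dual}) at each floor of the tower, starting from the top. We obtain
\[
c_\mu(\dd)=\int_{\mathcal X}P_{\dd}\prod_i s_{\mu_i^\vee}(E_i).
\]
Now substitute (\ref{eqn:P}) and the class of $\mathcal X$. The flag bundle of $E_i$ over the Grassmannian of $U_i$ is $\Fl(a^i)$, with $A^i_0=S_i$. Finally $\eu(S_i^*\otimes E_j)\,\Gamma(E_{i,\bullet},E_{j,\bullet})=\Gamma(A^i,A^j)$.
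\end{proof}

Let $Q$ be star-shaped again. For a leg $0,1,\dots,r$ define $f_i\in H^*(\Fl(a^i))$ by $f_r=1$ and
\[
f_{i-1}=
\begin{cases}
T_{a^i\leftarrow a^{i-1}}\big(s_{\mu_i^\vee}(E_i)f_i\big)&\text{if } i-1\to i,\\
T_{a^i\to a^{i-1}}\big(s_{\mu_i^\vee}(E_i)f_i\big)&\text{if } i\to i-1.
\end{cases}
\]
Write $f^l$ for the class $f_0$ of the $l$th leg. Proposition \ref{prop:integral} becomes
\begin{equation}\label{eqn:center}
c_\mu(\dd)=\int_{\Fl(a^0)}s_{\mu_0^\vee}(E_0)\prod_l f^l=\int_Y\prod_l f^l .
\end{equation}
Because of the Schur factors, the $f^l$ need not be simple. We will postpone all these multiplications to the end of the leg, at the cost of enlarging the flags at both ends.

\subsection{Transport along an arrow}\label{sec:transport}

In this subsection $b$ and $c$ denote arbitrary types. The pieces of $\Fl(b[m])$ are $m$ bundles $K_j$, the middle pieces $B_t$, and $m$ bundles $L_j$. Put $K=\bigoplus K_j$ and $L=\bigoplus L_j$.

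\begin{definition}
Let $\theta\in H^*(\Fl(b[m]))$, and let $\Psi$ be a polynomial in the Chern classes of the $K_j$ and $L_j$. The pair $(\theta,\Psi)$ \emph{represents} a class $f\in H^*(\Fl(b))$ if
\[
\int_{\Fl(b[m])}\theta\,\Psi\,\phi(B)=\int_{\Fl(b)}f\,\phi(B)
\]
for every polynomial $\phi$ in the Chern classes of the pieces $B_t$.
\end{definition}

\begin{lemma}\label{lem:transport}
Let $b$ and $c$ have the same length, with $\delta=|c|-|b|\ge0$. Suppose that $(\theta,\Psi)$ represents $f\in H^*(\Fl(b))$. Then
\begin{enumerate}
\item $\big(T_{b[m]\to c[m]}\,\theta,\ \Psi\,\eu(L)^\delta\big)$ represents $T_{b\to c}f$;
\item $\big(T_{b[m]\leftarrow c[m]}\,\theta,\ \Psi\,\eu(K^*)^\delta\big)$ represents $T_{b\leftarrow c}f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\tilde B=(K_\bullet,B,L_\bullet)$ and $\tilde C=(K'_\bullet,C,L'_\bullet)$ for the pieces of $\Fl(b[m])$ and $\Fl(c[m])$. Let $\bar B$ and $\bar C$ be the subquotients obtained by merging all the middle pieces. Let $\mathcal F$ be the flag manifold of type $(k,\dots,k,|c|,N-k,\dots,N-k)$.

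There is a forgetful fibration $\Fl(c[m])\to\mathcal F$. There is also a map $\Fl(b[m])\to\mathcal F$, which merges the middle pieces and adds a constant summand $\C^\delta$ to the result. Their fiber product $Z\subset\Fl(b[m])\times\Fl(c[m])$ is the bundle over $\Fl(b[m])$ of flags of type $c$ in $\bar B\oplus\C^\delta$. On $Z$ we have $K'_j\cong K_j$ and $L'_j\cong L_j$.

The class of $Z$ is the pull-back of the class of the diagonal of $\mathcal F$. Writing the latter as $\Gamma$, in either order of the two factors, gives
\[
\Gamma(B,C)\,[Z]=\Gamma(\tilde B,\tilde C)\,\eu(L')^\delta,\qquad
\Gamma(C,B)\,[Z]=\Gamma(\tilde C,\tilde B)\,\eu(K'^*)^\delta .
\]
By the first identity, for every polynomial $\phi$,
\[
\int_{\Fl(c[m])}(T_{b[m]\to c[m]}\theta)\,\Psi\,\eu(L')^\delta\phi(C)
=\int_Z\theta\,\Psi\,\Gamma(B,C)\,\phi(C)
=\int_{\Fl(b[m])}\theta\,\Psi\,\psi(B).
\]
Here $\psi$ is the push-forward of $\Gamma(B,C)\phi(C)$ along the flag bundle of $\bar B\oplus\C^\delta$. It is a universal polynomial in the Chern classes of the $B_t$. By hypothesis the last integral is $\int_{\Fl(b)}f\,\psi(B)$. On $\Fl(b)$ the bundle $\bar B$ is trivial, so this equals
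\[
\int_{\Fl(b)\times\Fl(c)}f\,\Gamma(B,C)\,\phi(C)=\int_{\Fl(c)}(T_{b\to c}f)\,\phi(C).
\]
This proves (1). The second identity gives (2) in the same way.
\end{proof}

\begin{lemma}\label{lem:insert}
Suppose that $(\theta,\Psi)$ represents $f\in H^*(\Fl(a^i))$, with $\theta$ on $\Fl(a^i[m])$. Let $a$ be a type of length $p+1$ with $\delta=N+|a|-n_i\ge0$. Let $\kappa_s=N-k-(\mu_i')_{k+1-s}$ for $1\le s\le k$. On $\Fl(a[m+1])$ let $K_{\rm new}$ and $L_{\rm new}$ be the two innermost added pieces, and let $K$ be the sum of the first $m$ pieces. Then
\[
\Big(T_{(a^i)^\circ[m]\leftarrow a[m+1]}\,\theta,\quad
\Psi\,\eu(K^*)^\delta\,s_{\kappa+(|a|^k)}(K_{\rm new}^*)\,\eu(L_{\rm new})^{|a|}\Big)
\]
represents $T_{a^i\leftarrow a}\big(s_{\mu_i^\vee}(E_i)\,f\big)\in H^*(\Fl(a))$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:transport}(2) to $b=(a^i)^\circ$ and $c=a[1]$. The pieces of these two types are aligned as follows:
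\[
\begin{array}{cccccc}
A^i_0&0&A^i_1&\cdots&A^i_p&0\\
K_{\rm new}&A_0&A_1&\cdots&A_p&L_{\rm new}.
\end{array}
\]
Hence $\Gamma(C,B)=\eu(K_{\rm new}^*\otimes E_i)\,\Gamma(A,A^i)$. So the first entry of the displayed pair, together with $\Psi\eu(K^*)^\delta$, represents
\[
h=\int_{\Fl(a^i)}\eu(K_{\rm new}^*\otimes E_i)\,\Gamma(A,A^i)\,f\ \in H^*(\Fl(a[1])).
\]

Embed $\Fl(a)\times\Gr(k,N)$ in $\Fl(a[1])$ by direct sum in $\C^{|a|}\oplus\C^N$. The image is the transverse zero locus of the natural maps $K_{\rm new}\to\C^{|a|}$ and $\C^{|a|}\to L_{\rm new}$. Its class is $\eu(K_{\rm new}^*)^{|a|}\eu(L_{\rm new})^{|a|}$. Therefore, for every polynomial $\phi$,
\[
\int_{\Fl(a[1])}h\,s_{\kappa+(|a|^k)}(K_{\rm new}^*)\,\eu(L_{\rm new})^{|a|}\,\phi(A)
=\int_{\Fl(a)\times\Gr(k,N)}h\,s_\kappa(K_{\rm new}^*)\,\phi(A).
\]
On $\Gr(k,N)$ the class $s_\kappa(K_{\rm new}^*)$ is Poincar\'e dual to $s_{\mu_i'}(K_{\rm new}^*)$. By (\ref{eqn:cauchy}), integrating over the Grassmannian replaces the factor $\eu(K_{\rm new}^*\otimes E_i)$ in $h$ by $s_{\mu_i^\vee}(E_i)$. This proves the lemma.
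\end{proof}

\subsection{Iterated application along a leg}

\begin{proposition}\label{prop:leg}
In the notation of Section \ref{sec:recipe}, the pair $\big(\theta,\ \tau\prod_i\eu(L_i)^{q_i}\big)$ represents $f_0$.
\end{proposition}

\begin{proof}
The pair $(1,1)$ represents $f_r$. Suppose that $(\theta_i,\Psi_i)$ represents $f_i$.

If $i-1\to i$, apply Lemma \ref{lem:insert} with $a=a^{i-1}$. If $i\to i-1$, apply it with $a=a^i$, which gives a pair representing $s_{\mu_i^\vee}(E_i)f_i$. Then apply Lemma \ref{lem:transport}(1), with $\delta=n_{i-1}-n_i\ge0$.

In both cases $|a|=g_i$, and $N+g_i-n_i\ge0$. We obtain a pair $(\theta_{i-1},\Psi_{i-1})$ representing $f_{i-1}$, with $\theta_{i-1}$ as in (\ref{eqn:theta}) and
\[
\Psi_{i-1}=\Psi_i\cdot s_{\kappa+(g_i^k)}(K_i^*)\,\eu(L_i)^{g_i}\,
\prod_{j>i}\eu(K_j^*)^{N+g_i-n_i}\,\prod_{j\ge i}\eu(L_j)^{n_{i-1}-g_i}.
\]
Multiplication by $\eu(K_j^*)$ adds $1$ to each of the $k$ parts of a Schur class of $K_j^*$. Collecting the factors for $i=r,\dots,1$ gives the exponents (\ref{eqn:exponents}).
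\end{proof}

\subsection{The branch vertex}

We can now prove (\ref{eqn:main}). Let $b^l$, $b$ and $c$ again be the types of Section \ref{sec:recipe}, and let $A$ be the pieces of $\Fl(a^0)$. Since $\Gamma(A,A')$ is the class of the diagonal of $\Fl(a^0)$, Proposition \ref{prop:leg} gives
\[
f^l=\int_{\Fl(b^l)}\theta^l\,\tau^l\;\Gamma(A,A')\prod_i\eu(L_i)^{q_i}\ \in H^*(\Fl(a^0)).
\]
Restrict the pieces $C$ of $\Fl(c)$ to $\Fl(a^0)$. No nonzero piece of $C$ precedes a piece $K_i$. The pieces of $C$ that precede $L_i$ filter a trivial bundle of rank $q_i$. Hence on $\Fl(a^0)\times\Fl(b^l)$,
\[
\Gamma(A,A')\prod_i\eu(L_i)^{q_i}=\Gamma(C,B^l).
\]
Moreover $\prod_l\Gamma(C,B^l)$ is the pull-back of $\Gamma(C,B)$ along the direct sum embedding $\iota$. Substituting in (\ref{eqn:center}), we find
\[
c_\mu(\dd)=\int_{Y\times\prod_l\Fl(b^l)}\iota^*\Gamma(C,B)\prod_l\theta^l\tau^l
=\int_{\prod_l\Fl(b^l)}\iota^*\omega\,\prod_l\theta^l\tau^l
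=\int_{\Fl(b)}\omega\,\hat\theta\,\hat\tau .
\]
The last step is the projection formula together with Lemma \ref{lem:sum}. This proves (\ref{eqn:main}) and Theorem \ref{thm:main}. \qed

\subsection{The converse}

Let $z_1=w_0u$, $z_2=w_0v$ and $z_3=w$, where $w_0$ is the longest element of $S_n$. Put a space of dimension $n$ at the center, and spaces of dimensions $1,\dots,n-1$ along each leg, increasing toward the center. For $1\le t\le n$ let $d^t$ be $1$ at the center. At the vertex of dimension $j$ on the $l$th leg, let $d^t$ be $1$ if $z_l(t)\le j$ and $0$ otherwise.

The variety $\tilde V$ is irreducible. Consider the open subset where every arrow is injective on the associated graded of the flag of subrepresentations. It is nonempty. A point of it is a representation with injective arrows, which defines three complete flags in $\C^n$, together with a fourth flag lying in the Schubert cells indexed by $z_1,z_2,z_3$ relative to these three.

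The codimensions of these cells add up to $\binom n2$, so $\dim\tilde V=\dim V$. By Kleiman's transversality theorem the degree of $\rho$ is $c_{u,v}^w$. Thus $P_{\dd}$ is the constant $c_{u,v}^w$, which proves Theorem \ref{thm:converse}. \qed

\section{On Buch's conjecture}

Theorem \ref{thm:main} and Reineke's resolution give the cohomological part of Buch's conjecture for Dynkin quivers, in the following enumerative form.

\begin{corollary}
For a Dynkin quiver, $c_\mu(\overline\Omega)$ is either zero or the number of points in the intersection of three explicit Schubert varieties in general position. The rule of \cite{Lam}, applied to the triple $u,v,w$ of Section \ref{sec:recipe}, is a counting rule for $c_\mu(\overline\Omega)$.
\end{corollary}

For a quiver without oriented cycles that is not star-shaped, we do not know whether $c_\mu(\dd)$ is a single structure constant of polynomial size. A weaker statement follows by substituting (\ref{eqn:dominant}) for each arrow in Proposition \ref{prop:integral}. This writes $c_\mu(\dd)$ as a sum of products, over the vertices, of intersection numbers of Schubert classes. So the generating functions of \cite{R} have nonnegative coefficients after straightening for all such quivers, whether or not $\rho$ is birational.

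Our argument does not extend to the $K$-theoretic coefficients of \cite{buch} as it stands. A $K$-theoretic Schubert structure constant is computed with the ideal sheaf of the whole boundary of a Schubert variety. The analogue of Proposition \ref{prop:integral} only produces boundary divisors pulled back from Grassmannians. We leave open whether the $K$-theoretic quiver coefficients of types $D$ and $E$ are $K$-theoretic Schubert structure constants.

\begin{thebibliography}{99}

\bibitem{BS} N.~Bergeron and F.~Sottile, Schubert polynomials, the Bruhat order, and the geometry of flag manifolds, Duke Math. J. 95 (1998), 373--423.

\bibitem{buch} A.~S.~Buch, Quiver coefficients of Dynkin type, Michigan Math. J. 57 (2008), 93--120.

\bibitem{BF} A.~S.~Buch and W.~Fulton, Chern class formulas for quiver varieties, Invent. Math. 135 (1999), 665--687.

\bibitem{BSY} A.~S.~Buch, F.~Sottile and A.~Yong, Quiver coefficients are Schubert structure constants, Math. Res. Lett. 12 (2005), 567--574.

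\bibitem{DSW} H.~Derksen, A.~Schofield and J.~Weyman, On the number of subrepresentations of a general quiver representation, J. London Math. Soc. 76 (2007), 135--147.

\bibitem{Fei} J.~Fei, Flag varieties of general quiver representations: characteristic classes and semi-invariants, arXiv:2607.12458.

\bibitem{KR} R.~Kinser and J.~Rajchgot, Type $A$ quiver loci and Schubert varieties, J. Commut. Algebra 7 (2015), 265--301.

\bibitem{KMS} A.~Knutson, E.~Miller and M.~Shimozono, Four positive formulae for type $A$ quiver polynomials, Invent. Math. 166 (2006), 229--325.

\bibitem{Lam} T.~Lam, A combinatorial rule for Schubert multiplication, arXiv:2612.22673.

\bibitem{Mac} I.~G.~Macdonald, Notes on Schubert polynomials, LACIM, Montr\'eal, 1991.

\bibitem{Man} L.~Manivel, Symmetric functions, Schubert polynomials and degeneracy loci, SMF/AMS Texts and Monographs 6, 2001.

\bibitem{reineke} M.~Reineke, Quivers, desingularizations and canonical bases, in: Studies in memory of Issai Schur, Progr. Math. 210, Birkh\"auser, 2003, 325--344.

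\bibitem{framed} M.~Reineke, Framed quiver moduli, cohomology, and quantum groups, J. Algebra 320 (2008), 94--115.

\bibitem{R} R.~Rim\'anyi, Quiver polynomials in iterated residue form, J. Algebraic Combin. 40 (2014), 527--542.

\bibitem{nonneg} A nonnegative formula for Schubert structure constants, preprint, arXiv:2612.18835.

\end{thebibliography}

\end{document}
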